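\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\medskip\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\KL}{\mathrm{KL}}

\begin{document}

\title{\textbf{A polynomial-time approximation scheme for robust linear classification with many classes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper considers linear classification into $k$ classes when the covariates in $\R^d$ are Gaussian and the labels are arbitrary. If $\opt$ is the error of the best linear rule, the best previous guarantee in time polynomial in $d$, $k$ and $1/\epsilon$ is $\widetilde O(k\cdot\opt)+\epsilon$. A procedure is given with error $(1+\mu)\opt+\epsilon$ and running time $(dk/\epsilon)^{\poly(1/\mu)}$. In particular, error $\opt+\epsilon$ is attainable in time $(dk)^{\poly(1/\epsilon)}$, where polynomial regression takes time $d^{\poly(k/\epsilon)}$. The same bounds hold against the best partition of $\R^d$ into $k$ convex sets, and for covariates with a bounded density relative to the Gaussian law. The main tool is a sequence of random tournaments, which reduces $k$ classes to a number of classes that depends only on the accuracy. For statistical query algorithms, an exponent polynomial in $1/\mu$ is necessary already for two classes.
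\end{abstract}

\noindent\textbf{MSC}{\small: 68Q32, 62H30, 62G35}

\noindent\textbf{Keywords}{\small: Agnostic learning; Approximation scheme; Convex partitions; Multiclass linear classifiers; Robustness.}

\section{Introduction\label{S1}}

Linear rules are the standard way of predicting a nominal response from a vector of covariates. They are the Bayes rules of the polytomous logistic model and of linear discriminant analysis, and they form the last layer of most neural classifiers. In applications such as diagnostic coding or image recognition the number of categories is large, and many of the recorded labels disagree with every linear rule. It is then natural to ask how much accuracy a computationally feasible procedure must give up, and whether the loss grows with the number of categories.

Formally, we observe independent copies of a pair $(X,Y)$ with values in $\R^d\times[k]$, where $[k]=\{1,\dots,k\}$. The vector $X$ follows the standard Gaussian law $\gamma$, and nothing is assumed about $Y$ given $X$. A multiclass linear classifier (MLC) is a rule
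\begin{equation}
f(x)=\arg\max_{j\in[k]}\,(w_j\cdot x+b_j),\label{mlc}
\end{equation}
with ties resolved in favor of the smallest index. The error of a classifier $h:\R^d\to[k]$ is $\err(h)=\Pr(h(X)\ne Y)$. The agnostic learning problem is to compute a classifier whose error is close to the infimum $\opt$ of the errors of the rules (\ref{mlc}). Empirical risk minimization does this with polynomially many observations, so the difficulty is computational. The next example shows what goes wrong with the two usual reductions to binary problems.

\begin{example}[One against one, and one against all]
Take $w_j=je_1$, with intercepts such that the classes of (\ref{mlc}) are $k$ consecutive parallel slabs. Give the label $1$ to a set of probability $\eta$ inside the last slab. The rule has error $\eta$, but each of its $k-1$ comparisons of class $1$ with another class is wrong on this same set. An analysis that adds up pairwise errors therefore pays $(k-1)\eta$.

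Alternatively, one may try to learn each class against its complement. With $w_1=0$ and $b_1=0$, the first class can be any intersection of $k-1$ closed halfspaces. For $k$ polynomial in $d$, learning such sets to a small constant excess error has complexity $d^{\widetilde\Omega(\log k)}$ in the statistical query model (Hsu et al., 2022).\hfill$\square$
\end{example}

For two classes the problem is well understood. Error $O(\opt)+\epsilon$ is attainable in polynomial time (Awasthi, Balcan and Long, 2017; Diakonikolas, Kane and Stewart, 2018). For halfspaces through the origin, so is $(1+\mu)\opt+\epsilon$ for every fixed $\mu>0$ (Daniely, 2015; Diakonikolas et al., 2021a). For $k$ classes, the polynomial regression of Kalai et al.\ (2008) gives $\opt+\epsilon$ in time $d^{\poly(k/\epsilon)}$, and Diakonikolas et al.\ (2025) obtained $O(\opt)+\epsilon$ in time $\poly(d)2^{\poly(k/\epsilon)}$. Diakonikolas, Iakovidis and Ma (2026) asked which error guarantees are achievable in time $\poly(d,k,1/\epsilon)$, and obtained $\widetilde O(k^{3/2}\sqrt{\opt})+\epsilon$. The best bounds known to us are those of Diakonikolas, Kane and Ma (2026), valid for all log-concave covariates. They are $\widetilde O(k\cdot\opt)+\epsilon$ in polynomial time and $O(k)\opt+\epsilon$ in quasi-polynomial time. That paper and Diakonikolas et al.\ (2026) also reach the factor $1+\mu$ for Boolean functions of a fixed number of halfspaces. There the time is quasi-polynomial in $1/\epsilon$, and the exponent of $d$ grows with the number of halfspaces.

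In this paper we answer the question of Diakonikolas, Iakovidis and Ma (2026): every fixed factor larger than one is achievable in time $\poly(d,k,1/\epsilon)$. The result is stated in Section \ref{S2}. Section \ref{S3} treats a small number of classes under a reweighted Gaussian law. Section \ref{S4} contains the central step, which removes $k$ from the exponent. Section \ref{S5} passes from additive to relative error and discusses the tuning parameter $\mu$. Section \ref{S8} concludes. All proofs are in the Appendix.

\section{An approximation scheme for convex packings\label{S2}}

Our procedure conditions and reweights the data, so it is convenient to allow more general covariates from the start. We also enlarge the class of competitors.

\begin{definition}
A random vector $X$ is $M$-smooth if $\Pr(X\in A)\le M\gamma(A)$ for every Borel set $A$. The law of $(X,Y)$ is called $M$-smooth if $X$ is.
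\end{definition}

Gaussian covariates correspond to $M=1$. Conditioning an $M$-smooth law on an event of probability $p$ gives an $(M/p)$-smooth law. This is true even if the event involves $Y$ and auxiliary randomness.

\begin{definition}
A convex packing is a tuple $K=(K_1,\dots,K_k)$ of pairwise disjoint, possibly empty, convex subsets of $\R^d$. From now on,
\[
\opt=\inf_K\,\Pr(X\notin K_Y),
\]
where the infimum is over all convex packings.
\end{definition}

The classes of an MLC form a convex packing, so this value of $\opt$ is at most the one in Section \ref{S1}. Every upper bound below therefore also holds against the best MLC.

We assume $d,k\ge2$, and write $\poly(z)$ for a quantity bounded by $Cz^C$ with $C$ an absolute constant. Running time counts real arithmetic operations and bounds the sample size. As usual, random draws and eigendecompositions are treated as exact. All classifiers that we compute are deterministic and can be evaluated within the stated running time.

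\begin{theorem}\label{T:main}
Let $M\ge1$ and $\mu,\epsilon\in(0,1/2]$. There is an algorithm that, given independent observations from any $M$-smooth law on $\R^d\times[k]$, runs in time $(dkM/\epsilon)^{\poly(1/\mu)}$ and returns, with probability at least $9/10$, a classifier $h$ with
\[
\err(h)\le(1+\mu)\opt+\epsilon .
\]
\end{theorem}

Here and in Theorems \ref{T:few} and \ref{T:add}, the confidence can be raised to $1-\beta$ at a cost polynomial in $\log(1/\beta)$. One halves the additive tolerance, repeats the algorithm $O(\log(1/\beta))$ times, and keeps the output that is best on a fresh sample.

\section{Few classes under smooth covariates\label{S3}}

The following theorem will be applied with a constant number $t$ of classes and with $M$ a power of $k$. Its running time must therefore be polynomial in $M$.

\begin{theorem}\label{T:few}
Let $t\ge2$ and $\delta\in(0,1/2]$. For any $M$-smooth law on $\R^d\times[t]$, a classifier with error at most $\opt+\delta$ can be computed, with probability at least $9/10$, in time $(dM)^{\poly(t/\delta)}$.
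\end{theorem}

Like that of Diakonikolas et al.\ (2025), the algorithm enlarges a subspace $V$ step by step and finally searches inside it. Write $x_V$ for the orthogonal projection of $x$ on $V$. Let $G$ be standard Gaussian on $V^\perp$ and independent of $(X,Y)$, and consider the rotation used by Maurey and Pisier (Pisier, 1986),
\begin{equation}
X^{V,\theta}=X_V+\cos\theta\,X_{V^\perp}+\sin\theta\,G,\qquad
\Xi^{V,\theta}=-\sin\theta\,X_{V^\perp}+\cos\theta\,G .\label{rot}
\end{equation}
We denote this pair by $(X',\Xi)$ when $\theta$ is an independent uniform angle in $[0,\pi/2]$. As in denoising score matching (Vincent, 2011), we regress $\Xi$ on suitable features of $(X',Y)$. If some component $u\cdot\Xi$ can be predicted, then $u$ is added to $V$. An entropy count, similar to that of Impagliazzo, Moore and Russell (2014), shows that this happens only $O(\log M)$ times for fixed $t$ and $\delta$. If no component can be predicted, then a nearly optimal rule depends on $X_V$ alone, and exhaustive search finds it in time polynomial in $M$.

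\section{Random tournaments for reducing the number of classes\label{S4}}

Fix an integer $t\ge2$. A \emph{selector} is a function $g$ that assigns to each $x\in\R^d$ and each nonempty $T\subseteq[k]$ with $|T|\le t$ an element $g(x,T)\in T$.

\begin{definition}
Let $T$ be a random subset of $[k]$ with at most $t$ elements, jointly distributed with $(X,Y)$. A selector $g$ is accurate for $T$ if, for every convex packing $K$,
\begin{equation}
\Pr\{T\ne\emptyset,\ g(X,T)=Y\}\ \ge\ \Pr\{Y\in T,\ X\in K_Y\}-\frac1t .\label{acc}
\end{equation}
\end{definition}

For each value of $T$ this is a problem with at most $t$ classes, to which Theorem \ref{T:few} applies. We use selectors to improve a vector $q(\cdot\mid x)$ of category probabilities.

\begin{definition}
Let $q_0(y\mid x)=1/k$. Given $q_r$, draw $J_2,\dots,J_t$ from $q_r(\cdot\mid X)$, independently of each other and of $Y$ given $X$. Put
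\[
T_r=\{Y,J_2,\dots,J_t\}\quad\text{if }Y\notin\{J_2,\dots,J_t\},\qquad T_r=\emptyset\quad\text{otherwise.}
\]
For a selector $g_r$, let $\widetilde q_r(\cdot\mid x)$ be the law of the winner $g_r(x,\{J_1,\dots,J_t\})$ among $t$ independent draws from $q_r(\cdot\mid x)$. The tournament update is
\begin{equation}
q_{r+1}=\Big(1-\frac1t\Big)q_r+\frac1t\,\widetilde q_r .\label{upd}
\end{equation}
The list at stage $r$ is $\mathcal L_r(x)=\{j:q_r(j\mid x)\ge1/t\}$. It has at most $t$ elements.
\end{definition}

One update can lower the log-likelihood of an observation by at most $2/t$, however outlying it is. On the other hand, it nearly doubles the probability of an unlikely label that wins its tournaments. This asymmetry gives the next theorem, whose proof does not use smoothness.

\begin{theorem}\label{T:list}
Let $R=\lceil t\log k\rceil$, and suppose that $g_r$ is accurate for $T_r$ for $r=0,\dots,R-1$. Then for every convex packing $K$ there is $r<R$ such that
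\[
\Pr\{X\in K_Y,\ Y\notin\mathcal L_r(X)\}\le\frac{15}{t}.
\]
\end{theorem}

Reductions of the label set to a short list appear in multiclass boosting (Brukhim et al., 2023) and in the study of agnostic sample complexity (Cohen et al., 2025), where they call a learner for all $k$ labels. The tournaments of Beygelzimer, Langford and Ravikumar (2009) control regret relative to the Bayes rule, and greedy mixture updates were analyzed by Li and Barron (1999). Theorem \ref{T:list} calls a learner for $t$ labels only and competes with the best member of a class. Its loss does not accumulate over the $R$ stages. Choosing from the list with one more selector gives the following result.

\begin{theorem}\label{T:add}
Let $\delta\in(0,1/2]$. For any $M$-smooth law on $\R^d\times[k]$, a classifier with error at most $\opt+\delta$ can be computed, with probability at least $9/10$, in time $(dkM)^{\poly(1/\delta)}$.
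\end{theorem}

Theorem \ref{T:add} remains informative when most labels are wrong, where a bound of the form $O(\opt)$ says nothing. If some MLC is correct with probability $\alpha$, it gives accuracy $0.99\alpha$ in time $(dkM)^{\poly(1/\alpha)}$.

\section{Relative error and the tuning parameter $\mu$\label{S5}}

To obtain Theorem \ref{T:main} we apply Theorem \ref{T:add}, with a tolerance that depends only on $\mu$, to a sequence of reweighted laws. This is a multiclass form of smooth agnostic boosting (Gavinsky, 2003; Feldman, 2010), which Diakonikolas, Kane and Ma (2026) use for the same purpose with binary labels. The weights follow the projected gradient rule of Zinkevich (2003).

\medskip
\noindent\fbox{\parbox{0.96\textwidth}{
\textbf{Algorithm for error $(1+\mu)\opt+\epsilon$}
\begin{itemize}
\item \textbf{Fix:} $a=\mu/4$, $R'=\lceil16/\epsilon^2\rceil$ and $\omega_1(x,y)=0$.
\item \textbf{For} $r=1,\dots,R'$:
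\begin{itemize}
\item Accept each fresh observation $(x,y)$ with probability $\omega_r(x,y)$. On the accepted observations run Theorem \ref{T:add}, with smoothness $4M/\epsilon$ and $\delta=a^2$, to get $h_r$. If too few are accepted, let $h_r$ be constant.
\item Put $\ell_r(x,y)=\I\{h_r(x)\ne y\}$, and let $\omega_{r+1}$ be $\omega_r+(\ell_r-a^2)/\sqrt{R'}$, clipped to $[0,1]$.
\end{itemize}
\item \textbf{Vote:} Let $\widetilde h_r(x)=j$ if at least $(1-a)R'$ of the values $h_1(x),\dots,h_{R'}(x)$ equal $j$. If there is no such $j$, let $\widetilde h_r(x)=h_r(x)$.
\item \textbf{Return:} the $\widetilde h_r$ with the smallest error on a fresh sample.
\end{itemize}}}

\begin{remark}\label{R:lower}
Taking $\mu=\epsilon$ in Theorem \ref{T:main} gives error $\opt+2\epsilon$. For $k=2$ and $M=1$, a statistical query algorithm with this guarantee needs $2^{d^{\Omega(1)}}$ queries or tolerance $d^{-\Omega(1/\epsilon^2)}$, for small fixed $\epsilon$ and large $d$ (Diakonikolas et al., 2021b). In that model, therefore, the exponent must grow polynomially with $1/\mu$, and the factor $1$ is not attainable in time $\poly(d,k,1/\epsilon)$.
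\end{remark}

\section{Concluding Remarks\label{S8}}

Under Gaussian covariates, every approximation factor larger than one is attainable for multiclass linear classification at a cost polynomial in the number of classes. It matters that different cells carry different labels. By Example 1, a single cell can be hard to learn once all the other labels are merged.

The exponents in our bounds are large and have not been optimized, and the classifier returned is in general not of the form (\ref{mlc}). We also do not cover all log-concave covariates, as Diakonikolas, Kane and Ma (2026) do with their weaker error bound. The Gaussian law enters only through Theorem \ref{T:few}. A version of that theorem for another reference law would carry Theorems \ref{T:main} and \ref{T:add} over to that law.

\appendix
\section{Appendix}

\subsection{Preliminary facts}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_\gamma$ for the norm of $L^2(\gamma)$. The symbol $\|\cdot\|$ denotes the $L^2$ norm of a random variable or the operator norm of a matrix. The Hermite polynomials $H_\alpha$, in any orthonormal coordinates, are normalized to be orthonormal in $L^2(\gamma)$. We use the following standard facts.

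\begin{itemize}
\item[(F1)] If $\E|Z|^2\le A$, the average of $A/(\zeta^2\beta)$ or more copies of $Z$ is within $\zeta$ of $\E Z$ with probability at least $1-\beta$.
\item[(F2)] A polynomial $p$ of degree at most $m$ satisfies $\|p\|_{L^s(\gamma)}\le(s-1)^{m/2}\|p\|_\gamma$ for $s\ge2$ (Janson, 1997, Chapter 5). It also satisfies $\mathrm{Var}_\gamma(p)\le\int|\nabla p|^2d\gamma\le m\|p\|_\gamma^2$.
\item[(F3)] A law on $\R$ with mean $m$ has Kullback--Leibler divergence at least $m^2/2$ from $\mathcal N(0,1)$.
\item[(F4)] Let $f:\R\to[0,1]$ be $A$-Lipschitz with period $4B$. Its Fej\'er mean of order $m$ has the form $\sum_{|j|\le m}c_je^{\mathrm i\pi jz/(2B)}$ with $|c_j|\le1$. It takes values in $[0,1]$ and is uniformly within $O(AB/\sqrt m)$ of $f$.
\end{itemize}

Halfspaces of a subspace $V$ may be open or closed, and they include $\emptyset$ and $V$.

\begin{lemma}\label{L:cover}
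Let $Z$ have a density on a subspace $V$ of dimension at most $n$, where $n\ge1$, and let $\eta\in(0,1/2]$. From copies of $Z$ one can compute, in time $\eta^{-O(n)}\poly(d)$, a family of $\eta^{-O(n)}$ halfspaces of $V$ which is an $\eta$-cover with probability at least $1-e^{-n}$. This means that every halfspace differs from some member on a set of $Z$-probability at most $\eta$.
\end{lemma}

\begin{proof}
Symmetric differences of two halfspaces have VC dimension $O(n)$. By the $\epsilon$-net theorem (Blumer et al., 1989), a sample of size $m=\lceil Cn/\eta^2\rceil$ meets every such set of probability above $\eta$, except with probability $e^{-n}$. So it suffices to keep one halfspace for each dichotomy of the sample that halfspaces induce. The sample is almost surely in general position. Hence each dichotomy arises by taking an oriented hyperplane through $\dim V$ of the points and perturbing it so that those points fall on prescribed sides. There are at most $2^{n+1}(em/n)^n=\eta^{-O(n)}$ such choices.
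\end{proof}

\subsection{How to obtain the regression features?}

Increasing $M$ if necessary, we assume that $L=\log M\ge8$. The first lemma isolates a subspace of dimension polylogarithmic in $M$, outside which moments are bounded. Such subspaces are used by Diakonikolas, Kane and Ma (2026), and we find ours with the influence matrix of Diakonikolas et al.\ (2021a). A net of this subspace would have quasi-polynomial size. We use instead its polynomials of degree about $L/\log L$, which form a space of polynomial dimension.

\begin{lemma}\label{L:exp}
Let $Z$ be $M$-smooth, $\rho\ge1$ and $\zeta,\beta\in(0,1)$. Put
\[
D=\lceil250\rho^4+2\log(4/\zeta)\rceil,\qquad D'=D+\lceil4L/\log L\rceil .
\]
From copies of $Z$ one can compute, in time $(dM)^{O(D^2)}/\beta$ and with probability at least $1-\beta$, a set of $(dM)^{O(D^2)}$ Hermite polynomials of degree at most $D+D'$ with the following property. For every $\xi$ with $|\xi|\le\rho$, some complex linear combination $p_\xi$ of them, with coefficient vector of norm at most $2$, satisfies $\|e^{\mathrm i\xi\cdot Z}-p_\xi(Z)\|\le\zeta$.
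\end{lemma}

\begin{proof}
Let $p=\sum_{|\alpha|\le2D}\E\{H_\alpha(Z)\}H_\alpha$, so that $\E f(Z)=\int pf\,d\gamma$ for all polynomials $f$ of degree at most $2D$. By (F2),
\[
\|p\|_\gamma^2=\E\,p(Z)\le\{\E|p(Z)|^L\}^{1/L}\le M^{1/L}\|p\|_{L^L(\gamma)}\le eL^D\|p\|_\gamma .
\]
Since $\E H_\alpha(Z)^2\le M$, (F1) gives an empirical version $\widehat p$ with $\|\widehat p-p\|_\gamma\le1$ and $\int\widehat p\,d\gamma=1$. Let $S$ be the span of the eigenvectors of $\int\nabla\widehat p\,\nabla\widehat p^{\,T}d\gamma$ with eigenvalues above $1$. Bounding the trace by (F2), we get
\[
\dim S\le2D(eL^D+1)^2=L^{O(D)} .
\]

Let $v\in S^\perp$ be a unit vector and $f(x)=(v\cdot x)^{2D}$. Under $\gamma$, the conditional expectation of $\widehat p$ given $v\cdot x$ has mean $1$. By (F2) and Jensen's inequality, its variance is at most $\int(v\cdot\nabla\widehat p)^2d\gamma\le1$. Hence $\int\widehat pf\,d\gamma\le\sqrt2\|f\|_\gamma$, and
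\begin{equation}
\E(v\cdot Z)^{2D}\le(1+\sqrt2)\|f\|_\gamma\le3(4D)^D .\label{mom}
\end{equation}
The same bound holds for a standard Gaussian vector.

In coordinates adapted to $S\oplus S^\perp$, we output the Hermite polynomials of degree less than $D'$ in $x_S$ and less than $D$ in $x_{S^\perp}$. Their number is at most $(\dim S+1)^{D'}(d+1)^D$. This is $(dM)^{O(D^2)}$, because $D'D\log L=O(D^2L)$.

Now fix $\xi$. Let $p_2(x)=\sum_{j<D}(\mathrm i\xi_{S^\perp}\cdot x)^j/j!$. By Taylor's formula and (\ref{mom}),
\[
\|e^{\mathrm i\xi_{S^\perp}\cdot Z}-p_2(Z)\|\le\frac{\sqrt3\,\rho^D(4D)^{D/2}}{D!}\le\sqrt3\Big(\frac{2e\rho}{\sqrt D}\Big)^D\le\sqrt3\,e^{-D}\le\frac\zeta2 .
\]
The same estimate under $\gamma$ shows that $\|p_2\|_\gamma\le2$.

Let $p_1$ be the part of degree less than $D'$ of the Hermite expansion of $e^{\mathrm i\xi_S\cdot x}$, so that $\|p_1\|_\gamma\le1$. The component of degree $j$ of this expansion has squared norm $e^{-|\xi_S|^2}|\xi_S|^{2j}/j!$. Therefore
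\[
\|e^{\mathrm i\xi_S\cdot x}-p_1\|_\gamma^2\le\frac{\rho^{2D'}}{D'!}\le\Big(\frac{e\rho^2}{D'}\Big)^{D'}\le(D')^{-D'/2}\le e^{-D-L}.
\]
The last step uses $\log D'\ge2$ and $\log D'\ge\frac12\log L$. Since $x_S$ and $x_{S^\perp}$ are independent under $\gamma$, smoothness gives
\[
\|\{e^{\mathrm i\xi_S\cdot Z}-p_1(Z)\}\,p_2(Z)\|^2\le M\cdot e^{-D-L}\cdot4\le\zeta^2/4 .
\]
By the triangle inequality, $p_\xi=p_1p_2$ has error at most $\zeta$. The norm of its coefficient vector is $\|p_1\|_\gamma\|p_2\|_\gamma\le2$.
\end{proof}

For the next lemma and the proof of Theorem \ref{T:few}, fix
\[
\nu=\frac{\delta}{4t},\qquad\kappa=\frac{\delta\nu}{128t^2},\qquad n=\lceil3L+2\kappa^{-2}\log(Mt)\rceil+1,\qquad\beta_0=\frac1{100n}.
\]
Then $n\le L\,\poly(t/\delta)$ and $e^{-n}\le\beta_0$. Given a subspace $V$, call a function \emph{admissible} if it has the form
\[
\varphi(x)=\prod_{l=1}^{t-1}f_l\{a_l(x_V)+v_l\cdot x\}.
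\]
Here each $a_l$ is affine and each $v_l$ is a unit vector of $V^\perp$. Each $f_l:\R\to[0,1]$ is $(3/\nu)$-Lipschitz, constant on $(-\infty,-1]$ and constant on $[1,\infty)$. No bound is imposed on the coefficients of $a_l$.

\begin{lemma}\label{L:feat}
There is $\Lambda=(dM)^{\poly(t/\delta)}$ such that the following holds. Let $Z$ be $M$-smooth, let $\dim V\le n$, and suppose that $\E(v\cdot Z)^2\le5$ for all unit $v\in V^\perp$. From copies of $Z$ one can compute, in time $\Lambda$ and with probability at least $1-2\beta_0$, a map $\Phi:\R^d\to\R^N$ such that:
\begin{enumerate}
\item[i)] $N\le\Lambda$, $\E|\Phi(Z)|^4\le\Lambda$, and $\Phi$ can be evaluated in time $\Lambda$;
\item[ii)] for every admissible $\varphi$ there is $c$ with $|c|\le\Lambda$ and $\|\varphi(Z)-c\cdot\Phi(Z)\|\le\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be admissible and $B=\lceil9\sqrt t/\kappa\rceil$. By Chebyshev's inequality, the event $\mathcal E=\{\max_l|v_l\cdot Z|\le B\}$ fails with probability at most $5t/B^2\le\kappa^2/16$. Let $\widehat a_l$ be $a_l$ clipped to $[-B-1,B+1]$ and then rounded down to a multiple of $\kappa\nu/(24t)$. On $\mathcal E$ the clipping does not change the $l$-th factor of $\varphi(Z)$, and the rounding changes it by at most $\kappa/(8t)$.

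For each possible value $b$ of $\widehat a_l$, extend $z\mapsto f_l(b+z)$ from $[-B,B]$ by reflection to a function of period $4B$. By (F4), its Fej\'er mean of a fixed order $m=\poly(t/\delta)$ is within $\kappa/(8t)$ of it. Substituting these means for the factors of $\varphi$ gives a function $\varphi_1$ with values in $[0,1]$, and $|\varphi(Z)-\varphi_1(Z)|\le\kappa/4$ on $\mathcal E$. Thus $\|\varphi(Z)-\varphi_1(Z)\|\le\kappa/2$.

Splitting according to the value of $(\widehat a_1,\dots,\widehat a_{t-1})$ and expanding the product, we can write
\[
\varphi_1(x)=\sum_{j=1}^{Q}c_j\,\I\{x_V\in C_j\}\,e^{\mathrm i\xi_j\cdot x},\qquad|c_j|\le1,\quad|\xi_j|\le\rho:=2tm .
\]
Each $C_j$ is an intersection of $2(t-1)$ halfspaces of $V$. The number $Q\le\poly(t/\delta)^t$ can be taken to be the same for all $\varphi$.

Put $\zeta=\kappa/(4Q)$ and $\eta=\zeta^2/(2t)$. Apply Lemma \ref{L:cover} to $Z_V$, and Lemma \ref{L:exp} to $Z$ with $\beta=\beta_0$. The coordinates of $\Phi$ are the products $\I\{x_V\in\widehat C\}H_\alpha(x)$, where $\widehat C$ is an intersection of $2(t-1)$ members of the cover and $H_\alpha$ is given by Lemma \ref{L:exp}. We have $D+\log(1/\eta)\le\poly(t/\delta)$ and $n\le L\,\poly(t/\delta)$, so
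\[
N\le\eta^{-O(nt)}(dM)^{O(D^2)}\le(dM)^{\poly(t/\delta)} .
\]
By (F2), each coordinate has fourth moment at most $M9^{D+D'}$. This proves i).

For ii), replace each halfspace defining $C_j$ by its approximation in the cover, and call the resulting set $\widehat C_j$. Then
\[
\|\I\{Z_V\in C_j\}e^{\mathrm i\xi_j\cdot Z}-\I\{Z_V\in\widehat C_j\}p_{\xi_j}(Z)\|\le\sqrt{2t\eta}+\zeta=2\zeta .
\]
Multiply by $c_j$, sum over $j$ and take real parts. This gives $c$ with $|c|\le2Q$ and $\|\varphi_1(Z)-c\cdot\Phi(Z)\|\le\kappa/2$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T:few}]
Every estimate below is computed from fresh observations.

\emph{Step 1: the initial subspace.} By (F1), estimate $\E XX^T$ within $1$ in operator norm, with failure probability $1/100$. Let $V_0$ be the span of the eigenvectors of the estimate with eigenvalues above $4$, and let $n_0=\dim V_0$. Then $\E(v\cdot X)^2\le5$ for unit $v\in V_0^\perp$, and $\E|X_{V_0}|^2\ge3n_0$. Jensen's inequality gives
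\[
e^{3n_0/4}\le\E\exp(|X_{V_0}|^2/4)\le M2^{n_0/2},
\]
so $n_0\le3L$.

Let $V\supseteq V_0$. The map $(X,G)\mapsto(X^{V,\theta},\Xi^{V,\theta})$ is orthogonal, so $(X',\Xi)$ has density at most $M$ relative to the standard Gaussian law on $\R^d\times V^\perp$. Moreover, (\ref{rot}) shows that for unit $v\in V^\perp$
\begin{equation}
\E(v\cdot X')^2\le5,\qquad\E(v\cdot\Xi)^2\le5 .\label{second}
\end{equation}

\emph{Step 2: one round.} Starting from $V=V_0$, repeat the following at most $n$ times. Apply Lemma \ref{L:feat} to $Z=X'$. With $e_1,\dots,e_t$ the standard basis of $\R^t$, put
\[
F=e_Y\otimes\Phi(X'),\qquad\Gamma=\E FF^T,\qquad\Omega=\E\,\Xi F^T,\qquad\lambda=\Lambda^{-2}.
\]
By (F1), a sample of size $(dM)^{\poly(t/\delta)}$ gives empirical matrices such that, except with probability $\beta_0$,
\begin{equation}
\|\widehat\Gamma-\Gamma\|\le\lambda,\qquad\|\widehat\Omega-\Omega\|\le\kappa\sqrt\lambda .\label{est}
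\end{equation}
Write $|c|_*^2=c^T(\widehat\Gamma+\lambda I)c$. As $\widehat\Gamma$ is positive semidefinite, (\ref{est}) implies
\begin{equation}
\|c\cdot F\|^2\le|c|_*^2\le\|c\cdot F\|^2+2\lambda|c|^2,\qquad|(\widehat\Omega-\Omega)c|\le\kappa|c|_* .\label{norms}
\end{equation}
Compute the largest singular value of $\widehat\Omega(\widehat\Gamma+\lambda I)^{-1/2}$. If it is at most $2\kappa$, stop. Otherwise the singular vectors give a unit $u\in V^\perp$ and a vector $c$ with $|c|_*=1$ and $u^T\widehat\Omega c>2\kappa$. We then add $u$ to $V$. In this case (\ref{norms}) yields
\begin{equation}
\|c\cdot F\|\le1,\qquad\E\{(u\cdot\Xi)(c\cdot F)\}\ge\kappa .\label{gain}
\end{equation}

\emph{Step 3: the number of rounds.} For a random vector $Z$, let $\KL(Z,Y)$ be the divergence of the law of $(Z,Y)$ from the product of the standard Gaussian law and the uniform law on $[t]$. Let $\Psi(V)$ be the average of $\KL(X^{V,\theta},Y)$ over $\theta\in[0,\pi/2]$. The density ratio is at most $Mt$, so $0\le\Psi(V)\le\log(Mt)$.

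Let $W=V+\R u$, and define $X^{W,\theta}$ using the noise $G_{W^\perp}$. For fixed $\theta$, the vector $(X^{V,\theta},u\cdot\Xi^{V,\theta})$ is obtained from $(X^{W,\theta},u\cdot G)$ by rotating the two coordinates $(u\cdot X,u\cdot G)$. Also, $u\cdot G$ is standard Gaussian and independent of $(X^{W,\theta},Y)$. Rotation invariance, the chain rule and (F3) give
\begin{align*}
\KL(X^{W,\theta},Y)&=\KL\big((X^{V,\theta},u\cdot\Xi^{V,\theta}),Y\big)\\
&\ge\KL(X^{V,\theta},Y)+\tfrac12\,\|\E(u\cdot\Xi^{V,\theta}\mid X^{V,\theta},Y)\|^2 .
\end{align*}
Average over $\theta$. Since $c\cdot F$ is a function of $(X',Y)$, the Cauchy--Schwarz inequality and (\ref{gain}) give
\[
\Psi(W)-\Psi(V)\ge\tfrac12\|\E(u\cdot\Xi\mid X',Y,\theta)\|^2\ge\kappa^2/2 .
\]
So at most $2\kappa^{-2}\log(Mt)$ directions are added. The stopping rule is therefore met within $n$ rounds, and $\dim V\le n$ throughout. The total failure probability of these rounds is at most $3n\beta_0=3/100$.

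\emph{Step 4: the final subspace.} Let $\varphi$ be admissible, $i\in[t]$, and $v\in V^\perp$ a unit vector. By Lemma \ref{L:feat}, there is $c$ with $|c|\le\Lambda$ and $\|\I\{Y=i\}\varphi(X')-c\cdot F\|\le\kappa$. Then $\|c\cdot F\|\le2$, so $|c|_*^2\le6$ by (\ref{norms}). The stopping rule and (\ref{norms}) give $|v^T\Omega c|\le3\kappa|c|_*$. Together with (\ref{second}), this shows that
\begin{equation}
\big|\E[(v\cdot\Xi)\,\I\{Y=i\}\varphi(X')]\big|\le3\sqrt6\,\kappa+\sqrt5\,\kappa\le10\kappa .\label{small}
\end{equation}

A \emph{$V$-rule} is specified by halfspaces $A_{ij}$ of $V$, for $i\ne j$ in $[t]$, with $A_{ji}=V\setminus A_{ij}$. It predicts $i$ when $x_V\in\bigcap_{j\ne i}A_{ij}$, which holds for at most one $i$. Otherwise it predicts $1$. We claim that, for every convex packing $K$, some $V$-rule is correct with probability at least $\Pr(X\in K_Y)-\delta/2$.

By the separation theorem, there are affine functions $z_{ij}=-z_{ji}$, not identically zero, with $z_{ij}\ge0$ on $K_i$. A nonzero constant serves if one of the two sets is empty. Almost surely $z_{ij}(X)\ne0$, which proves the claim if $V=\R^d$. Otherwise, perturb the coefficients slightly, keeping $z_{ij}=-z_{ji}$, so that no gradient lies in $V$ and
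\[
\Pr\{z_{Yj}(X)\ge0\text{ for all }j\ne Y\}\ge\Pr(X\in K_Y)-\delta/8 .
\]
After rescaling, $z_{ij}(x)=a_{ij}(x_V)+v_{ij}\cdot x$ with $v_{ij}$ a unit vector of $V^\perp$.

Let $\sigma(z)$ equal $0$ for $z\le-\nu$ and $1$ for $z\ge0$. In between, let $\sigma(z)=3s^2-2s^3$ with $s=1+z/\nu$. Both $\sigma$ and $\nu\sigma'/2$ take values in $[0,1]$ and are $(3/\nu)$-Lipschitz. Put $U(x,i)=\prod_{j\ne i}\sigma(z_{ij}(x))$. Then
\[
\E\,U(X,Y)\ge\Pr(X\in K_Y)-\frac\delta8,\qquad\nabla_xU(x,i)=\frac2\nu\sum_{j\ne i}\varphi_{ij}(x)\,v_{ij},
\]
where each $\varphi_{ij}$ is admissible. The derivative of $X^{V,\theta}$ in $\theta$ is $\Xi^{V,\theta}$. Integrating over $[0,\pi/2]$ and using (\ref{small}), we get
\[
|\E\,U(X_V+G,Y)-\E\,U(X,Y)|=\frac\pi2\,|\E\{\Xi\cdot\nabla_xU(X',Y)\}|\le\frac{10\pi t^2\kappa}{\nu}\le\frac\delta4 .
\]
Given $(X_V,Y)$, each $z_{Yj}(X_V+G)$ is normal with variance $1$. It falls in $[-\nu,0]$ with probability at most $\nu/2$. Since $t\nu/2=\delta/8$,
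\[
\Pr\{z_{Yj}(X_V+G)>0\text{ for all }j\ne Y\}\ge\E\,U(X_V+G,Y)-\frac\delta8\ge\Pr(X\in K_Y)-\frac\delta2 .
\]
As $G$ is independent of $(X,Y)$, the last lower bound also holds for some fixed value $G=g$. The $V$-rule with $A_{ij}=\{x\in V:z_{ij}(x+g)>0\}$ for $i<j$ proves the claim.

\emph{Step 5: exhaustive search.} Apply Lemma \ref{L:cover} to $X_V$ with $\eta=\delta/(2t^2)$. Replacing the halfspaces $A_{ij}$, $i<j$, of a $V$-rule by members of the cover changes its error by at most $\delta/4$. There are $\eta^{-O(nt^2)}\le M^{\poly(t/\delta)}$ rules built from the cover, and the best of them has error at most $\opt+3\delta/4$. By Hoeffding's inequality, we can estimate all their errors within $\delta/8$, with failure probability $1/100$. The empirical minimizer then has error at most $\opt+\delta$. The failure probabilities add up to less than $1/10$, and every step takes time $(dM)^{\poly(t/\delta)}$.
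\end{proof}

\begin{proof}[Proof of Theorem \ref{T:list}]
For fixed $(x,y)$ and independent $J_2,\dots,J_t\sim q_r(\cdot\mid x)$, let
\[
s_r(x,y)=\Pr\big[y\notin\{J_2,\dots,J_t\},\ g_r(x,\{y,J_2,\dots,J_t\})=y\big].
\]
In a tournament of $t$ draws, consider the event that $y$ is drawn exactly once and wins. There are $t$ possible positions for $y$, and the selector sees only the unordered set. Hence $\widetilde q_r(y\mid x)\ge t\,q_r(y\mid x)s_r(x,y)$. Suppressing the arguments, (\ref{upd}) gives
\[
q_{r+1}\ge q_r\Big(1-\frac1t+s_r\Big)\ge q_r\Big(1-\frac1t\Big)(1+s_r)\ge q_r\,e^{-2/t}\,2^{s_r},
\]
because $t\ge2$ and $0\le s_r\le1$. Since $q_0=1/k$ and $q_R\le1$, for every $(x,y)$ we have
\[
(\log2)\sum_{r<R}s_r(x,y)\le\log k+\frac{2R}t\le\frac{3R}t .
\]
So $\E\,s_r(X,Y)\le3/(t\log2)$ for some $r<R$.

Now $\E\,s_r(X,Y)$ is the left side of (\ref{acc}) for $T_r$ and $g_r$. Since $(1-1/t)^{t-1}\ge1/e$,
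\[
\E\,s_r(X,Y)+\frac1t\ge\E\big[\I\{X\in K_Y\}\{1-q_r(Y\mid X)\}^{t-1}\big]\ge\frac1e\Pr\{X\in K_Y,\ Y\notin\mathcal L_r(X)\}.
\]
The result follows from $e(1+3/\log2)<15$.
\end{proof}

In the two remaining proofs, conditional laws are sampled by rejection. If the acceptance probability is at least $p$, then $m/(p\beta)$ draws yield $m$ accepted observations except with probability $\beta$, by Markov's inequality. Each call receives this sampling budget and its stated running time. It returns a constant classifier if either is exhausted. Thus the acceptance probabilities need not be known.

\begin{proof}[Proof of Theorem \ref{T:add}]
Let $t=\lceil17/\delta\rceil$. We first show how to compute an accurate selector whenever $(X,Y,T)$ can be sampled. There are at most $k^t$ nonempty sets $\tau\subseteq[k]$ with $|\tau|\le t$. Let $p_\tau=\Pr(T=\tau,\,Y\in\tau)$ and $p_*=1/(2tk^t)$. For $|\tau|\ge2$, obtain $g(\cdot,\tau)$ from Theorem \ref{T:few}, applied to the law of $(X,Y)$ given $\{T=\tau,\,Y\in\tau\}$, with smoothness $M/p_*$ and tolerance $1/(2t)$. For $|\tau|=1$ there is nothing to choose.

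If $p_\tau\ge p_*$, the conditional law is $(M/p_*)$-smooth. For every convex packing $K$, the sets $(K_j)_{j\in\tau}$ form a convex packing for the labels in $\tau$. So, when the call succeeds,
\[
\Pr\{T=\tau,\ g(X,\tau)=Y\}\ge\Pr\{T=\tau,\ Y\in\tau,\ X\in K_Y\}-\frac{p_\tau}{2t}.
\]
The values $p_\tau<p_*$ add up to at most $1/(2t)$. Summing over $\tau$ gives (\ref{acc}).

For $r=0,\dots,R-1$ in turn, compute a selector $g_r$ accurate for $T_r$ and a selector $g_r'$ accurate for $\mathcal L_r(X)$. Let $f_r(x)=g_r'(x,\mathcal L_r(x))$, with $f_r(x)=1$ if the list is empty. By (\ref{acc}) and Theorem \ref{T:list}, for every $K$ there is $r$ with
\[
\Pr\{f_r(X)=Y\}\ge\Pr\{Y\in\mathcal L_r(X),\ X\in K_Y\}-\frac1t\ge\Pr(X\in K_Y)-\frac{16}t .
\]
Hence $\min_r\err(f_r)\le\opt+16/t$. Estimate these $R$ errors within $1/(2t)$ and return the empirical minimizer. Its error is at most $\opt+17/t\le\opt+\delta$.

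Given $x$ and the vector $q_r(\cdot\mid x)$, the vector $q_{r+1}(\cdot\mid x)$ is computed exactly by summing over $k^t$ tuples. So all the vectors $q_r(\cdot\mid x)$ together require at most $Rk^t$ evaluations of selectors, and with them we can sample $T_r$ and evaluate $f_r$. There are at most $2Rk^t$ calls to Theorem \ref{T:few}, each taking time $(dM/p_*)^{\poly(t)}=(dkM)^{\poly(1/\delta)}$. We raise their confidence so that all calls with $p_\tau\ge p_*$, and the final estimates, succeed together with probability at least $9/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Consider the algorithm of Section \ref{S5}. All expectations are over $(X,Y)$. If $\E\omega_r\ge\epsilon/4$, the law of an accepted observation is $(4M/\epsilon)$-smooth. Theorem \ref{T:add} then gives $\E(\omega_r\ell_r)\le\E[\omega_r\I\{X\notin K_Y\}]+a^2\E\omega_r$ for every convex packing $K$. If $\E\omega_r<\epsilon/4$, then $\E(\omega_r\ell_r)<\epsilon/4$ whatever $h_r$ is. In both cases, since $0\le\omega_r\le1$,
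\begin{equation}
\E\{\omega_r(\ell_r-a^2)\}\le\opt+\epsilon/4 .\label{round}
\end{equation}

Fix $(x,y)$ and $b\in\{0,1\}$. Clipping does not increase the distance to $b$, so
\[
(\omega_{r+1}-b)^2\le(\omega_r-b)^2+\frac2{\sqrt{R'}}(\omega_r-b)(\ell_r-a^2)+\frac1{R'} .
\]
Summing over $r$ gives $\sum_r(b-\omega_r)(\ell_r-a^2)\le\sqrt{R'}$. Let $\overline\ell$ be the average of $\ell_1,\dots,\ell_{R'}$, and choose $b=\I\{\overline\ell>a^2\}$. Dividing by $R'$, taking expectations and using (\ref{round}), we obtain
\begin{equation}
\E(\overline\ell-a^2)_+\le\opt+\epsilon/2 .\label{plus}
\end{equation}

Let $\widetilde\ell(x,y)$ be the average over $r$ of $\I\{\widetilde h_r(x)\ne y\}$. If $\overline\ell\le a$, then $y$ wins the vote and $\widetilde\ell=0$. Suppose that $\overline\ell>a$. If another label wins the vote, then $\overline\ell\ge1-a$ and $\widetilde\ell=1$. If no label wins, then $\widetilde\ell=\overline\ell$. In either case $\widetilde\ell\le\overline\ell/(1-a)$, and $\overline\ell>a$ implies $(1-a)\overline\ell\le\overline\ell-a^2$. Therefore, everywhere,
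\[
\widetilde\ell\le(1-a)^{-2}(\overline\ell-a^2)_+\le(1+\mu)(\overline\ell-a^2)_+ .
\]
By (\ref{plus}) and $\mu\le1/2$, some $\widetilde h_r$ has error at most $(1+\mu)\opt+3\epsilon/4$. Estimating the $R'$ errors within $\epsilon/8$ and taking the minimizer adds at most $\epsilon/4$.

The algorithm makes $O(\epsilon^{-2})$ calls to Theorem \ref{T:add}, with smoothness $4M/\epsilon$ and tolerance $\mu^2/16$. Evaluating a weight requires at most $R'$ evaluations of classifiers. After raising the confidence of each call, the total time is $(dkM/\epsilon)^{\poly(1/\mu)}$ and the probability of success is at least $9/10$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abl} Awasthi, P., Balcan, M.-F. and Long, P. M. (2017). The power of localization for efficiently learning linear separators with noise. \textit{Journal of the ACM} \textbf{63}(6), Article 50.

\bibitem{blr} Beygelzimer, A., Langford, J. and Ravikumar, P. (2009). Error-correcting tournaments. arXiv:0902.3176.

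\bibitem{behw} Blumer, A., Ehrenfeucht, A., Haussler, D. and Warmuth, M. K. (1989). Learnability and the Vapnik--Chervonenkis dimension. \textit{Journal of the ACM} \textbf{36}, 929--965.

\bibitem{bdmm} Brukhim, N., Daniely, A., Mansour, Y. and Moran, S. (2023). Multiclass boosting: simple and intuitive weak learning criteria. \textit{Advances in Neural Information Processing Systems} \textbf{36}.

\bibitem{cohen} Cohen, A., Erez, L., Hanneke, S., Koren, T., Mansour, Y., Moran, S. and Zhang, Q. (2025). Sample complexity of agnostic multiclass classification: Natarajan dimension strikes back. arXiv:2511.12659.

\bibitem{dan} Daniely, A. (2015). A PTAS for agnostically learning halfspaces. \textit{Proceedings of the 28th Conference on Learning Theory}.

\bibitem{dikm} Diakonikolas, I., Iakovidis, G., Kane, D. M. and Ma, M. (2026). Gaussian partitioning for reliable learning of multi-index models. arXiv:2611.05264.

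\bibitem{dikz} Diakonikolas, I., Iakovidis, G., Kane, D. M. and Zarifis, N. (2025). Robust learning of multi-index models via iterative subspace approximation. arXiv:2502.09525.

\bibitem{dim} Diakonikolas, I., Iakovidis, G. and Ma, M. (2026). Polynomial-time robust multiclass linear classification under Gaussian marginals. arXiv:2605.21428.

\bibitem{dkktz} Diakonikolas, I., Kane, D. M., Kontonis, V., Tzamos, C. and Zarifis, N. (2021a). Agnostic proper learning of halfspaces under Gaussian marginals. arXiv:2102.05629.

\bibitem{dkm} Diakonikolas, I., Kane, D. M. and Ma, M. (2026). Robust learning of multi-index models under logconcave distributions via weak partial learners. arXiv:2610.41961.

\bibitem{dkpz} Diakonikolas, I., Kane, D. M., Pittas, T. and Zarifis, N. (2021b). The optimality of polynomial regression for agnostic learning under Gaussian marginals. arXiv:2102.04401.

\bibitem{dks} Diakonikolas, I., Kane, D. M. and Stewart, A. (2018). Learning geometric concepts with nasty noise. \textit{Proceedings of the 50th ACM Symposium on Theory of Computing}.

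\bibitem{fel} Feldman, V. (2010). Distribution-specific agnostic boosting. \textit{Proceedings of Innovations in Computer Science}.

\bibitem{gav} Gavinsky, D. (2003). Optimally-smooth adaptive boosting and application to agnostic learning. \textit{Journal of Machine Learning Research} \textbf{4}, 101--117.

\bibitem{hsu} Hsu, D., Sanford, C., Servedio, R. A. and Vlatakis-Gkaragkounis, E.-V. (2022). Near-optimal statistical query lower bounds for agnostically learning intersections of halfspaces with Gaussian marginals. arXiv:2202.05096.

\bibitem{imr} Impagliazzo, R., Moore, C. and Russell, A. (2014). An entropic proof of Chang's inequality. \textit{SIAM Journal on Discrete Mathematics} \textbf{28}, 173--176.

\bibitem{jan} Janson, S. (1997). \textit{Gaussian Hilbert Spaces}. Cambridge University Press.

\bibitem{kkms} Kalai, A. T., Klivans, A. R., Mansour, Y. and Servedio, R. A. (2008). Agnostically learning halfspaces. \textit{SIAM Journal on Computing} \textbf{37}, 1777--1805.

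\bibitem{lb} Li, J. Q. and Barron, A. R. (1999). Mixture density estimation. \textit{Advances in Neural Information Processing Systems} \textbf{12}.

\bibitem{pis} Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. \textit{Lecture Notes in Mathematics} \textbf{1206}, 167--241.

\bibitem{vin} Vincent, P. (2011). A connection between score matching and denoising autoencoders. \textit{Neural Computation} \textbf{23}, 1661--1674.

\bibitem{zin} Zinkevich, M. (2003). Online convex programming and generalized infinitesimal gradient ascent. \textit{Proceedings of the 20th International Conference on Machine Learning}.

\end{thebibliography}
\end{document}
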